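# The Dvoretzky covering problem for orbits of expanding maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition for shrinking balls centred along a typical orbit of an expanding map to cover a compact set infinitely often. The condition is the vanishing of a capacity, and it is the same as for independent centres. In particular, Shepp's criterion holds unchanged for the sequence $2^nx \bmod 1$. In dimension at least two, the capacity criterion is new even for independent uniform centres.

## 1. Introduction

Let $r_1\ge r_2\ge\dots>0$ tend to $0$, and let $B_n(y)=B(y,r_n)$ be the open Euclidean ball in $\mathbb T^d$. Let $X_1,X_2,\dots$ be random points with a common law $\mu$. We say that $(X_n)$ *covers* a set $A$ if, almost surely, every point of $A$ lies in infinitely many of the balls $B_n(X_n)$. Put
$$\Gamma(y,y')=\sum_{n\ge1}\mu\big(B_n(y)\cap B_n(y')\big),\qquad \mathcal E(\nu)=\iint e^{\Gamma}\,d\nu\,d\nu .$$
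A compact set has *zero capacity* if every probability measure $\nu$ on it has infinite energy $\mathcal E(\nu)$.

### Previous results

**Independent centres.** Answering a question of Dvoretzky, Shepp [16] proved that uniformly placed arcs of lengths $\ell_n=2r_n$ cover the circle if and only if
$$\sum_{n\ge1} n^{-2}\exp(\ell_1+\dots+\ell_n)=\infty .\tag{S}$$
Kahane [6] proved that a compact subset of the circle is covered if and only if it has zero capacity. In higher dimensions he treated homothetic simplices and left balls open. Anttila and Myllyoja [1] recently solved the problem for arbitrary measures in dimension one. Zhou [17] solved it for balls in dimension $d\ge2$ when the centres are uniform and $A$ is the whole torus.

**Dynamical centres.** Fan, Schmeling and Troubetzkoy [4] studied $X_n=2^nx$, with $x$ drawn from a Gibbs measure. They found the critical exponent for radii $n^{-\kappa}$; see also Liao and Seuret [8] for Markov maps. Hauke, Shubin, Stefanescu and Zafeiropoulos [5] showed that, for lacunary sequences and Lebesgue-typical $x$, radii $C/n$ cover the circle for large $C$ and fail for small $C$. For $2^nx$ their explicit covering constant is $16000$. Peres and Yang [12] found the first-order asymptotics of the related maximal gap. To my knowledge, no exact covering criterion was known for any expanding map, nor the critical constant for $2^nx$.

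### Results

Write $S=\operatorname{supp}\mu$ and $\mathcal F_n=\sigma(X_n,X_{n+1},\dots)$. A *convex set* means an open convex subset of a ball of radius $1/10$. We assume that there are $K\ge1$ and $0<\theta<1$ with the following properties.

**(H1) Doubling.** $\mu(B(y,2r))\le K\mu(B(y,r))$ for $y\in S$ and $r>0$.

**(H2) Decay of correlations against $L^1$.** For convex sets $D,D'$ and $m\le n<N$, almost surely
$$\big|\mathbb P(X_m\in D,\,X_n\in D'\mid\mathcal F_N)-\mathbb P(X_m\in D,\,X_n\in D')\big|\le K\theta^{N-n}.$$

**(H3) Short returns occur near few points.** There are sets $Z_1\subset Z_2\subset\cdots$ with $\#Z_k\le K^k$ such that the following holds. If $B=B(y,r)$, $r\le1/10$, $\operatorname{dist}(y,Z_k)>Kr$ and $1\le n-m\le k$, then
$$\mathbb P(X_m\in B\mid\mathcal F_n)\le K(\mu(B)+\theta^k)\quad\text{a.s. on }\{X_n\in B\}.$$

For an expanding map, $Z_k$ is the set of points of period at most $k$. Independent sequences satisfy (H2) and (H3) with $Z_k=\emptyset$.

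**Theorem 1.** *Assume (H1)–(H3), and let $A\subset S$ be compact. Consider the statements:*

*(i) an independent sequence with law $\mu$ covers $A$;*

*(ii) $(X_n)$ covers $A$;*

*(iii) $A$ has zero capacity.*

*Then (i)⇒(ii)⇒(iii). All three are equivalent if $d=1$, or if $\mu$ has a density bounded away from $0$ and $\infty$.*

No regularity of the radii is assumed beyond monotonicity.

**Proposition 2.** *Hypotheses (H1)–(H3) hold, and (i)–(iii) are equivalent, in the following cases. In (a)–(c), $X_n=T^nx$ and $x$ has law $\mu$.*

*(a) $T$ is a $C^2$ expanding circle map, and $\mu$ is the invariant Gibbs measure of a Hölder potential on the circle.*

*(b) $T$ is a $C^2$ expanding map of $\mathbb T^d$, and $\mu$ is its absolutely continuous invariant measure.*

*(c) $T$ is the Gauss map, or a piecewise $C^2$ map of $[0,1)\cong\mathbb T$ with finitely many branches and $\inf|T'|>1$. Here $\mu$ is a mixing invariant measure with density bounded below. This includes all $\beta$-transformations.*

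*(d) $X_n=q_nx \bmod 1$, where $x$ is uniform and $q_1<q_2<\cdots$ are positive integers with $q_n\mid q_{n+1}$.*

*(e) $(X_n)$ is a stationary Markov chain on $\mathbb T^d$ with a bounded transition density, some iterate of which is bounded below by a positive constant.*

*In each case, a compact set of positive capacity almost surely contains a point that lies in only finitely many balls.*

**Corollary 3.** *In case (d), for example for $2^nx$, arcs of lengths $\ell_n$ cover the circle if and only if (S) holds. Whenever $\mu$ is Lebesgue measure in Proposition 2, $\mathbb T^d$ is covered if and only if $\int e^{\Gamma(0,z)}dz=\infty$.*

**Corollary 4.** *In case (d), for almost every $x$, every real $y$ satisfies $\|q_nx-y\|<1/(2n)$ infinitely often. For each nonempty compact $A\subset\mathbb T$,*
$$\sup_{y\in A}\ \liminf_{n\to\infty}\,n\|q_nx-y\|=\tfrac12\dim_HA\quad\text{for almost every }x.$$
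*For the Gauss map, radii $c/n$ cover the circle if and only if $c\ge\log2$.*

Theorem 1 also extends Zhou's theorem to all compact sets and to non-uniform densities. We do not treat lacunary sequences without divisibility, and we do not prove (iii)⇒(i) for singular measures when $d\ge2$.

### Method

The key idea comes from the work of Aytaç, Freitas and Vaienti [2] on extreme values. Decay against $L^1$ bounds the probability of two nearby visits to a small ball by a multiple of the ball's measure. Consequently, clustering disappears at each non-periodic point.

Covering concerns uncountably many points and all scales at once, and (S) is sensitive to relative errors of order $(\log n)^{-1}$. We show that the total loss from clustering, summed over all scales, is finite outside an exceptional set. That set is always covered and carries no measure of finite energy.

## 2. Preliminaries

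Changing finitely many radii, assume $r_1\le1/100$. Put
$$v_n(y)=\mu(B_n(y)),\qquad V_n(y)=\sum_{m\le n}v_m(y).$$
For nonincreasing $f\ge0$,
$$\sum_nv_n(y)f(V_n(y))\le\int_0^\infty f(t)\,dt.\tag{1}$$

We use regular conditional distributions. By approximation from inside with a countable family of sets, (H2) and (H3) hold almost surely for all the relevant sets simultaneously.

Put $Z_0=\emptyset$ and
$$\kappa(y,r)=\sup\{k\ge0:\operatorname{dist}(y,Z_k)>Kr\},$$
with the convention $\theta^\infty=0$. By (H2) and (H3), for $m<n$ and $B=B(y,r)$,
$$\mathbb P(X_m\in B\mid\mathcal F_n)\le K\big(\mu(B)+\theta^{\max(n-m,\,\kappa(y,r))}\big)\quad\text{on }\{X_n\in B\}.\tag{2}$$
The triangle inequality gives
$$\kappa(x,r+s)\le\kappa(y,r)\quad\text{if }|x-y|\le s.\tag{3}$$

We also use the following fact.

**(N)** If $y\in S$ and $F\subset S\cap\overline B(y,Rr_n)$, then $F$ is contained in at most $C_R$ balls $B(y_i,r_n/2)$ with $y_i\in F$ and $V_n(y_i)\ge c_RV_n(y)$.

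To prove it, take a maximal $r_n/2$-separated subset of $F$. Then use (H1) and the inclusion $B_m(y)\subset B(y_i,(R+1)r_m)$ for $m\le n$.

Let $y\in S$ and $y',y''\in B(y,r_n/2)$. Then $B_m(y')\cap B_m(y'')\supset B(y,r_m/2)$ for $m\le n$, so $\Gamma(y',y'')\ge V_n(y)/K$. Hence $\nu(B(y,r_n/2))^2\le\mathcal E(\nu)e^{-V_n(y)/K}$. By (N), there is $c_0\in(0,1]$, independent of $\nu$, such that every finite-energy measure $\nu$ on $S$ satisfies
$$\nu(B(y,2r_n))\le C_\nu e^{-c_0V_n(y)}\qquad(y\in S).\tag{4}$$

### Two exceptional sets

Define
$$L_p=\{y\in S:\ v_n(y)\le n^{-9/10}\text{ for all }n\ge p\},$$
$$G_\lambda=\{y\in S:\ V_n(y)\le\lambda(1+\kappa(y,3r_n))\text{ for all }n\}.$$
The sets $L_p$ are compact because $v_n$ is lower semicontinuous. The sets $G_\lambda$ are Borel and increase with $\lambda$. Their points are non-periodic in a quantitative sense.

**Lemma 5.** *The set $S\setminus\bigcup_pL_p$ is covered by $(X_n)$, and it is null for every finite-energy measure on $S$.*

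*Proof.* This set is $\limsup H_n$, where $H_n=\{y\in S:v_n(y)>n^{-9/10}\}$. Let $F_n$ be a maximal $r_n/2$-separated subset of $H_n$. The balls $B(z,r_n/4)$, $z\in F_n$, are disjoint, so (H1) gives $\#F_n\le K^2n$.

For large $n$, choose at least $cn^{19/20}$ times in $[n/2,n]$ that are at least $n^{1/20}$ apart. Fix $z\in F_n$. By (H1) and (H2), at each chosen time the sequence visits $B(z,r_n/2)$ with probability at least $cn^{-9/10}$, conditionally on its positions at the later chosen times. The probability of no visit is therefore at most $\exp(-cn^{1/20})$.

A visit at time $m\le n$ gives $B(z,r_n/2)\subset B_m(X_m)$. By Borel–Cantelli, almost surely $H_n\subset\bigcup_{n/2\le m\le n}B_m(X_m)$ for all large $n$.

Finally, $V_n(z)\ge nv_n(z)\ge n^{1/10}$ on $F_n$. So (4) gives $\sum_n\nu(H_n)<\infty$. ∎

**Lemma 6.** *Let $A\subset S$ and $\alpha,\varepsilon>0$. For large $\lambda$, the set $A\setminus G_\lambda$ is contained in countably many balls $B(y_i,r_{n_i}/2)$ with $y_i\in A$ and $\sum_ie^{-\alpha V_{n_i}(y_i)}<\varepsilon$.*

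*Proof.* Let $F(z,t)$ be the set of $y\in A$ such that, for some $n$, both $|y-z|\le3Kr_n$ and $V_n(y)>t$. If it is nonempty, let $n$ be the least index that occurs, and let $y_*$ be a corresponding point. Then $F(z,t)\subset\overline B(y_*,6Kr_n)$. By (N), it is contained in at most $C$ balls $B(y_i,r_n/2)$ with $y_i\in A$ and $V_n(y_i)\ge ct$.

If $y\in A\setminus G_\lambda$, then $V_n(y)>\lambda k$ for some $n$, where $k=1+\kappa(y,3r_n)<\infty$. By the definition of $\kappa$, we have $y\in F(z,\lambda k)$ for some $z\in Z_k$. The resulting sum is at most $C\sum_{k\ge1}K^ke^{-\alpha c\lambda k}$, which tends to $0$ as $\lambda\to\infty$. ∎

### Blocks

Put
$$J_j=[j^2,(j+1)^2)\cap\mathbb N,\qquad I_j=\{n\in J_j:n\le(j+1)^2-\sqrt j\},$$
$$\rho_j=r_{j^2},\qquad\eta_j=3j^{-4/5}.$$
For $y\in L_p$ and $j^2\ge p$,
$$\sum_{n\in J_j}v_n(y)\le\#J_j\cdot v_{j^2}(y)\le\eta_j\le 3,\qquad\sum_{n\in J_j\setminus I_j}v_n(y)\le j^{-13/10}.\tag{5}$$
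Both $\eta_j^2$ and $j^{-13/10}$ are summable. We write $\mathbb P_j$ and $\mathbb E_j$ for conditioning on $\mathcal F_{(j+1)^2}$.

## 3. Proof that (i) implies (ii)

We replace one block at a time, as in Lindeberg's method. A sequence of random sets covers $A$ if, almost surely, each point of $A$ lies in infinitely many of them.

**Lemma 7.** *Let $A$ be compact. Let $O_j,O_j'$ be random finite unions of open balls, with the $O_j'$ mutually independent. Let $\mathcal G_j$ be a $\sigma$-field for which $O_{j+1},O_{j+2},\dots$ are measurable. Suppose there are summable $e_j\ge0$ such that, for large $j$, almost surely*
$$\mathbb P(U\subset O_j\mid\mathcal G_j)\ge\mathbb P(U\subset O_j')-e_j$$
*for all nonempty compact $U\subset A$. If $(O_j')$ covers $A$, then so does $(O_j)$.*

*Proof.* Take $(O_j')$ independent of everything else. For large $J\le j\le J'$, apply the hypothesis conditionally to
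$$U=A\setminus(O_J'\cup\dots\cup O_{j-1}'\cup O_{j+1}\cup\dots\cup O_{J'}).$$
The inequality is trivial if $U$ is empty. Take expectations and sum over $j$; the sum telescopes. Letting $J'\to\infty$ and using compactness, we get
$$\mathbb P\Big(A\subset\bigcup_{j\ge J}O_j\Big)\ge\mathbb P\Big(A\subset\bigcup_{j\ge J}O_j'\Big)-\sum_{j\ge J}e_j=1-\sum_{j\ge J}e_j.$$
The left side is nonincreasing in $J$, so it equals $1$ for every $J$. ∎

Let $\Pi$ be the Poisson process on $\mathbb N\times\mathbb T^d$ with intensity (counting measure)$\,\times\,\mu$. We identify a point $(n,x)$ with the ball $B_n(x)$. By Lemma 5, the next proposition proves (i)⇒(ii).

**Proposition 8.** *Let $A\subset L_p$ be compact. An independent sequence with law $\mu$ covers $A$ if and only if $\Pi$ does. In that case $(X_n)$ covers $A$.*

*Proof.* For nonempty compact $U\subset A$, put $D_n(U)=\{x:U\subset B_n(x)\}$. This is a convex set, contained in $B_n(y)$ for each $y\in U$.

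**Step 1: independent blocks.** Retain each point $(n,x)$ of $\Pi$ independently with some probability $\chi_n(x)$. Let $O_j'$ be the union of the retained balls with $n\in J_j$. We claim that, for $j^2\ge p$,
$$|\mathbb P(U\subset O_j')-\sigma|\le\eta_j^2,\qquad\text{where }\sigma=\sum_{n\in J_j}\int_{D_n(U)}\chi_n\,d\mu\le\eta_j.\tag{6}$$

The probability that some single ball contains $U$ lies between $1-e^{-\sigma}$ and $\sigma$. Suppose that $U\subset O'_j$ but no single ball contains $U$, and fix $y\in U$. Then one ball contains $y$, and a second ball contains a point of $U$ outside the first, chosen measurably as a function of the first. By (5), the expected number of such ordered pairs is at most $\eta_j^2$. This proves (6).

The same argument proves (6), with $\chi_n=1$, for the independent sequence. Applying Lemma 7 in both directions gives the first assertion.

**Step 2: dependent blocks.** Let $O_j=\bigcup_{n\in I_j}B_n(X_n)$. Fix $y\in U$, and let $\mathcal N$ count the $n\in I_j$ with $X_n\in D_n(U)$. By (H2),
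$$\mathbb E_j\mathcal N\ge\sum_{n\in I_j}\mu(D_n(U))-3Kj\theta^{\sqrt j}.$$
All these sets $D_n(U)$ lie in $B(y,\rho_j)$. Apply (2) to this ball and sum over $m<n$, using (5) and $\theta^{\max(a,\kappa)}\le\theta^{a/2}\theta^{\kappa/2}$. With $K_1=2K/(1-\sqrt\theta)$, this gives
$$\mathbb E_j\mathcal N^2\le(1+\delta)\,\mathbb E_j\mathcal N,\qquad\delta=K_1\big(\eta_j+\theta^{\kappa(y,\rho_j)/2}\big).$$
By Cauchy–Schwarz,
$$\mathbb P_j(U\subset O_j)\ge\mathbb P_j(\mathcal N\ge1)\ge\frac{\mathbb E_j\mathcal N}{1+\delta}.$$

Now choose $\chi_n=0$ for $n\in J_j\setminus I_j$, and
$$\chi_n(x)=\Big[1+K_1\big(\eta_j+\theta^{\kappa(x,2\rho_j)/2}\big)\Big]^{-1}\qquad(n\in I_j).$$
By (3), $\chi_n\le1/(1+\delta)$ on $D_n(U)$. By (6), Lemma 7 applies with $e_j=\eta_j^2+3Kj\theta^{\sqrt j}$.

It remains to show that the retained process $\Pi'$ covers $A$ whenever $\Pi$ does. Fix $M$, and let $U_M$ be the compact set of points of $A$ that lie in no retained ball of index at least $M$. We must show that $U_M$ is almost surely empty.

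**Step 3: almost surely $U_M\subset\bigcup_\lambda G_\lambda$.** For $n\in I_j$ we have $\chi_n\ge\chi_*:=(1+4K_1)^{-1}$. Let $y\in A$. A retained point $(m,x)$ with $M\le m\le n$ and $x\in B(y,r_m/2)$ gives a ball containing $B(y,r_n/2)$. By (H1) and (5), the number of such points is Poisson with mean at least $\chi_*V_n(y)/K-C_M$. Hence
$$\mathbb P\big(U_M\cap B(y,r_n/2)\ne\emptyset\big)\le e^{C_M}e^{-\chi_*V_n(y)/K}.$$
Lemma 6 with $\alpha=\chi_*/K$ proves the claim.

**Step 4: the discarded balls.** Let $y\in A\cap G_\lambda$, $n\in I_j$ with $j^2\ge p$, and $x\in B_n(y)$. By (3) and (5),
$$\kappa(x,2\rho_j)\ge\kappa(y,3\rho_j)\ge\frac{V_n(y)-3}{\lambda}-1.$$
The expected number of discarded balls containing $y$ is therefore at most
$$C+K_1\sum_j\eta_j^2+C_\lambda\sum_nv_n(y)\,\theta^{V_n(y)/(2\lambda)},$$
which is finite by (1).

On the event $U_M\ne\emptyset$, choose $y\in U_M$ measurably in terms of $\Pi'$. The discarded process is independent of $\Pi'$. So Step 3 and the last estimate show that $y$ almost surely lies in only finitely many balls of $\Pi$. If $\Pi$ covers $A$, it follows that $\mathbb P(U_M\ne\emptyset)=0$. ∎

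## 4. Proof that (ii) implies (iii)

Let $\nu$ be a finite-energy probability measure on $A$. We show that $(X_n)$ does not cover $A$, using the second-moment method of Billard and Kahane (see [6]). The new difficulty is that visits near distant points, such as $y$ and $Ty$, can be correlated at every scale.

If $\sum_nv_n(y)<\infty$ for some $y\in A$, Borel–Cantelli finishes the proof. Otherwise $\Gamma(y,y)=\infty$ on $A$, so $\nu$ has no atoms.

**Step 1: localisation.** By Lemmas 5 and 6 and (4), we may restrict $\nu$ to a compact subset of some $L_p\cap G_\lambda$ of positive measure. Put $\varepsilon=c_0/32$ and, for $m<n$,
$$\psi_{m,n}(y',y)=\mathbb P\big(X_m\in B_m(y'),\ X_n\in B_n(y)\big).$$
By (H2),
$$\psi_{m,n}(y',y)\le v_n(y)\big(v_m(y')+K\theta^{n-m}\big).\tag{7}$$

Choose $y_0\in\operatorname{supp}\nu$ outside the countable set $\bigcup_kZ_k$. Since $y_0\in L_p$, we have $\mu(\{y_0\})=0$. Hence
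$$\beta(\rho):=K\big(\mu(B(y_0,2\rho))+\theta^{\kappa(y_0,2\rho)}\big)\to0\quad\text{as }\rho\to0.$$
Fix a small $\rho$ with $\sum_{a\ge1}\min(\beta(\rho),K\theta^a)\le\varepsilon/2$. Restrict $\nu$ to $\overline B(y_0,\rho)$ and normalise it. From now on $y,y'\in\operatorname{supp}\nu$.

Take $M=J^2\ge p$ large, with $r_M\le\rho$ and $\eta_J\le\varepsilon/2$. For $M\le m<n$, inequality (2) for $B(y_0,2\rho)$ gives $\psi_{m,n}(y',y)\le\beta(\rho)v_n(y)$. For $n\in I_j$ with $j\ge J$, define
$$\gamma_n(y',y)=\sum_{m\in I_j,\ 1\le n-m\le V_n(y)}\psi_{m,n}(y',y).$$
Put $\gamma_n=0$ for all other $n$, and let $\Delta=\sum_n\gamma_n$. The two bounds on $\psi_{m,n}$, together with (5), give
$$\gamma_n(y',y)\le\varepsilon v_n(y).\tag{8}$$

Let $N>M$ be a perfect square. Put
$$E_y=\{X_n\notin B_n(y)\text{ for }M\le n<N\},\qquad W(y)=\sum_{M\le n<N}v_n(y).$$
Constants below do not depend on $N$, $y$ or $y'$.

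**Step 2: one point.** We show that
$$\mathbb P(E_y)\ge ce^{-W(y)},\tag{9}$$
by an induction of local-lemma type (compare [11]). Let $\pi_n$ be the probability that $X_k\notin B_k(y)$ for $n\le k<N$, with $\pi_n=1$ for $n\ge N$. With $g=\lceil n^{1/4}\rceil$, (H2) gives
$$\pi_{n+1}-\pi_n\le(v_n(y)+K\theta^g)\,\pi_{n+g}.$$
Suppose that $\pi_k\ge(1-2k^{-9/10})\pi_{k+1}$ for all $k>n$. Then $\pi_{n+1}\ge(1-2gn^{-9/10})\pi_{n+g}$. If $M$ is large enough and $n\ge M$, it follows that
$$\pi_n\ge\big(1-v_n(y)-n^{-3/2}\big)\pi_{n+1}.$$
This closes the backward induction. Multiplying these inequalities proves (9), since $\sum_n v_n(y)^2$ is bounded on $L_p$.

**Step 3: two points.** By Bonferroni's inequality and (H2), the $\mathbb P_j$-probability that $X_n\in B_n(y)\cup B_n(y')$ for some $n\in I_j$ is at least
$$\sum_{n\in I_j}\mu\big(B_n(y)\cup B_n(y')\big)-\sum_{u,u'\in\{y,y'\}}\ \sum_{\substack{m,n\in I_j\\m<n}}\psi_{m,n}(u',u)-Cj^2\theta^{\sqrt j}.$$
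By (7), (5) and (1), the terms with $n-m>V_n(u)$, summed over all blocks, contribute at most
$$C\sum_j\eta_j^2+C\sum_{u\in\{y,y'\}}\sum_nv_n(u)\theta^{V_n(u)}\le C.$$
Now condition successively on the later blocks and use $1-t\le e^{-t}$. By (5), the omitted times $J_j\setminus I_j$ cost a bounded factor. We obtain
$$\mathbb P(E_y\cap E_{y'})\le C\exp\Big(-W(y)-W(y')+\Gamma(y,y')+\sum_{u,u'\in\{y,y'\}}\Delta(u',u)\Big).\tag{10}$$

**Step 4: nearby points.** We claim that
$$\sum_{n:\ \varepsilon V_n(y)\le\Gamma(y,y')}\gamma_n(y',y)\le C.\tag{11}$$
We may assume $\Gamma(y,y')>0$. Let $m_0=\sup\{k:2r_k>|y-y'|\}\le\infty$, so that $\Gamma(y,y')\le V_{m_0}(y)$.

Consider a term $\psi_{m,n}$ in (11), and put $l=\min(m,m_0)$. Both $B_m(y')$ and $B_n(y)$ lie in $B(y,3r_l)$. By (2), (H1) and $y\in G_\lambda$,
$$\psi_{m,n}(y',y)\le Cv_n(y)\big(v_l(y)+\theta^{V_l(y)/\lambda}\big)\le Cv_n(y)(1+V_l(y))^{-9}.$$
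The last step uses $v_l(y)\le Cl^{-9/10}$ and $1+V_l(y)\le Cl^{1/10}$.

We have $V_m(y)\ge V_n(y)-3$ and $V_{m_0}(y)\ge\varepsilon V_n(y)$, so $1+V_l(y)\ge c(1+V_n(y))$. Since $\gamma_n$ has at most $V_n(y)$ terms,
$$\gamma_n(y',y)\le Cv_n(y)(1+V_n(y))^{-8}.$$
Now (1) proves (11). Taking $y'=y$ shows in particular that $\Delta(y,y)\le C$.

**Step 5: correlated pairs are rare.** Put
$$f_{n,s}(x)=\nu\{y\in B_n(x):V_n(y)\ge s\}.$$
By Fubini, (4) and (1),
$$\sum_n\int f_{n,s}^2\,d\mu\le\int\sum_{n:V_n(y)\ge s}v_n(y)\,\nu(B(y,2r_n))\,d\nu(y)\le Ce^{-c_0s/2}.$$
Let $R_t(y',y)=\sum_{n:V_n(y)>t}\gamma_n(y',y)$. Group its terms by the lag $a=n-m$, and apply Cauchy–Schwarz for each $a$:
$$\begin{aligned}\iint R_t\,d\nu\,d\nu&\le\sum_{a\ge1}\sum_{n>a}\mathbb E\big[f_{n-a,0}(X_{n-a})\,f_{n,\max(a,t)}(X_n)\big]\\&\le C\sum_{a\ge1}e^{-c_0\max(a,t)/4}\le Ce^{-4\varepsilon t}.\end{aligned}$$

Let $\tau(y',y)$ be the least integer $t\ge0$ with $R_t\le1$. Markov's inequality gives $(\nu\times\nu)(\tau>t)\le Ce^{-4\varepsilon t}$, so $e^{3\varepsilon\tau}$ is integrable.

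If $\varepsilon\tau\le\Gamma$, then (11) gives $\Delta\le C$. Otherwise $\Gamma<\varepsilon\tau$, and (8) gives $\Delta\le\varepsilon\tau+1$. Thus $e^{\Gamma+2\Delta}\le Ce^\Gamma+Ce^{3\varepsilon\tau}$, and
$$\iint e^{\Gamma+2\Delta}\,d\nu\,d\nu<\infty.\tag{12}$$

**Step 6: conclusion.** Let $\mathcal Z_N=\int\mathbf 1_{E_y}e^{W(y)}d\nu(y)$. By (9), $\mathbb E\mathcal Z_N\ge c$. Also,
$$2e^{\Delta(y,y')+\Delta(y',y)}\le e^{2\Delta(y,y')}+e^{2\Delta(y',y)}.$$
Together with (10), (12) and $\Delta(y,y)\le C$, this gives $\mathbb E\mathcal Z_N^2\le C$. Hence $\mathbb P(\mathcal Z_N>0)\ge c^2/C$ for all $N$.

The compact sets $A\setminus\bigcup_{M\le n<N}B_n(X_n)$ decrease with $N$. Their intersection is therefore nonempty with positive probability. ∎

## 5. Proof that (iii) implies (i)

Suppose that the independent sequence does not cover $A$. We construct a nonzero finite-energy measure on $A$.

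By Lemma 5 and Proposition 8, $\Pi$ fails to cover some $A\cap L_p$. Passing to a compact subset, assume that $A$ lies in a closed cube $Q_0$ of diameter at most $1/100$ and is not covered by $\Pi$.

Let $U$ be the set of points of $A$ that lie in no ball of $\Pi$. For each $M$, there is a positive probability that $\Pi$ has no balls of index below $M$, independently of its other balls. Hence $\mathbb P(U\ne\emptyset)>0$.

### Dimension one

This case also follows from [1]. We include a short version of the leftmost-point argument of [6].

Let $\nu(\cdot)=\mathbb P(U\ne\emptyset,\ \min U\in\cdot)$, and fix $y'\in A$. Delete all balls containing $y'$, and let $Y\le y'$ be the least point of $A$ that is then uncovered.

If no deleted ball contains $Y$, then $\min U=Y$. Otherwise a deleted ball contains $[Y,y']$, and $U$ has no point $\le y'$. The deleted balls are independent of $Y$, so
$$\mathbf 1_{\{y\le y'\}}\,\nu(dy)=e^{-\Gamma(y,y')}\,\mathbb P(Y\in dy).$$
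Thus $\int_{y\le y'}e^{\Gamma(y,y')}d\nu(y)\le1$ for all $y'\in A$. By symmetry, $\mathcal E(\nu)\le2$.

### Bounded densities in any dimension

We combine positive association, which Zhou [17] also uses, with a flow construction in the spirit of Lyons [9].

Subdivide $Q_0$ dyadically into closed cubes, and write $Q_i$ for the $2^d$ children of a cube $Q$. Put
$$h(Q)=\mathbb P(U\cap Q\ne\emptyset),\qquad H(Q)=\sum_ih(Q_i),\qquad\Lambda(F)=\sum_n\mu\{x:F\subset B_n(x)\}.$$
Note that $h(Q)\le H(Q)$ and $h(Q)\le e^{-\Lambda(Q)}$.

**Step 1: a branching inequality.** Condition on the absence of balls containing $Q$, an event of probability $e^{-\Lambda(Q)}$. The remaining balls form a Poisson process, and the events $\{U\cap Q_i\ne\emptyset\}$ are decreasing. By the Harris inequality [7, Theorem 20.4], decreasing events of a Poisson process are positively correlated. So
$$\mathbb P(U\cap Q_i\ne\emptyset,\ U\cap Q_l\ne\emptyset)\ge e^{\Lambda(Q)}h(Q_i)h(Q_l).$$
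If $\mathcal N\le2^d$ is the number of children that meet $U$, then
$$H(Q)-h(Q)=\mathbb E(\mathcal N-1)_+\ge2^{-d}\,\mathbb E\,\mathcal N(\mathcal N-1)\ge2^{-d}e^{\Lambda(Q)}\sum_{i\ne l}h(Q_i)h(Q_l).\tag{13}$$

**Step 2: energy on the tree.** Choose a random ray of nested cubes $\xi$ by starting at $Q_0$ and moving from $Q$ to $Q_i$ with probability $h(Q_i)/H(Q)$. Let $\omega(Q)$ be the probability that it visits $Q$. Every visited cube meets $A$, so the ray converges to a point $y(\xi)\in A$. Let $\nu$ be the law of this point.

Put $a_k=\sum\omega(Q)^2/h(Q)$, summed over the cubes of generation $k$ with $\omega(Q)>0$. Then $a_{k+1}=\sum\omega(Q)^2/H(Q)$, summed over the same cubes. By (13),
$$e^{\Lambda(Q)}\sum_{i\ne l}\omega(Q_i)\omega(Q_l)\le2^d\omega(Q)^2\,\frac{H(Q)-h(Q)}{H(Q)^2}\le2^d\omega(Q)^2\Big(\frac1{h(Q)}-\frac1{H(Q)}\Big).$$

Take two independent rays $\xi,\xi'$. Let $\Lambda_k$ be the value of $\Lambda$ on their last common cube of generation at most $k$. Sum the last inequality over generations below $k$, and use $e^{\Lambda(Q)}\le1/h(Q)$ in generation $k$. This gives
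$$\mathbb Ee^{\Lambda_k}\le2^d(a_0-a_k)+a_k\le2^d/h(Q_0).$$
By monotone convergence, $\Lambda_\infty=\lim_k\Lambda_k$ satisfies $\mathbb Ee^{\Lambda_\infty}<\infty$.

**Step 3: comparison with $\Gamma$.** Let $0<s=|y-y'|<2r_n$. The bounds on the density give
$$\mu\big(B_n(y)\setminus B_n(y')\big)\ge cr_n^{d-1}s,\qquad\mu\big(B_n(y)\setminus B(y,r_n-\delta s)\big)\le C\delta r_n^{d-1}s.$$
For a small fixed $\delta\in(0,1/2)$, it follows that $\mu(B_n(y)\cap B_n(y'))\le\mu(B(y,r_n-\delta s))$. Summing over $n$,
$$\Gamma(y,y')\le\Lambda\big(B(y,\delta|y-y'|)\big)\qquad(y\ne y').\tag{14}$$

Fix $t>0$ and define
$$\varrho(y)=\sup\{0<r\le\operatorname{diam}Q_0:\Lambda(B(y,r))>t\},$$
with $\sup\emptyset=0$. By inclusion of balls, $\varrho$ is $1$-Lipschitz.

Suppose that $y,y'\in A$ and $\Gamma(y,y')>t$. Then $\varrho(y)$ and $\varrho(y')$ are positive and at least $\delta|y-y'|$. This follows from (14), or from monotone convergence when $y=y'$. By the Lipschitz property, their ratio is at most $1+1/\delta$.

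For a ray with $\varrho(y(\xi))>0$, let $Q(\xi)$ be its first cube of diameter less than $\varrho(y(\xi))$. This diameter is at least $\varrho(y(\xi))/2$, and $\Lambda(Q(\xi))>t$.

If $\Gamma(y(\xi),y(\xi'))>t$, the cubes $Q(\xi)$ and $Q(\xi')$ therefore have comparable diameters, and their distance is at most a constant times either diameter. These conditions define a symmetric relation $\sim$ on dyadic cubes, whose degree is bounded independently of $t$. With $w(Q)=\mathbb P(Q(\xi)=Q)$,
$$(\nu\times\nu)(\Gamma>t)\le\sum_{Q\sim Q'}w(Q)w(Q')\le C\sum_Qw(Q)^2\le C\,\mathbb P(\Lambda_\infty>t).$$
Integrating against $e^tdt$ gives $\mathcal E(\nu)<\infty$. This completes the proof of Theorem 1. ∎

## 6. Examples and corollaries

### Proof of Proposition 2

**Hypothesis (H1).** Gibbs measures of Hölder potentials for conformal expanding maps are doubling [13]. This gives (a). In the other cases $\mu$ has a density bounded above and below.

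**Hypothesis (H2) in cases (a)–(c).** Define the normalised transfer operator by $\mathcal P\phi(X_2)=\mathbb E[\phi(X_1)\mid X_2]$. The conditional probability in (H2) equals
$$\mathcal P^{N-n}\big(\mathbf 1_{D'}\,\mathcal P^{n-m}\mathbf 1_D\big)(X_N).\tag{15}$$
We use the standard estimate $\|\mathcal P^g\phi-\int\phi\,d\mu\|\le C\theta_0^g\|\phi\|$, with $\theta_0<1$. It holds in a Hölder norm in (a) and (b), by Ruelle's theorem [3, 14]. It holds in the bounded-variation norm in (c), by [15]. For $\beta$-transformations the density is bounded below [10].

In (c), indicators of arcs have uniformly bounded variation, so (15) gives (H2).

In (a) and (b), bound each indicator above and below by $s^{-1}$-Lipschitz functions with values in $[0,1]$ that agree with it outside the $s$-neighbourhood of the boundary. This neighbourhood has measure $O(s^\alpha)$ for some $\alpha>0$, by the Gibbs property in (a) and by convexity in (b). Since $\mathcal P$ is positive, the error in (H2) is $O(\theta_0^{N-n}s^{-2}+s^\alpha)$. Take $s=\theta_0^{(N-n)/3}$.

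**Hypothesis (H3) in cases (a) and (b).** Let $Z_k$ be the set of points of period at most $k$. Its size grows at most exponentially. If $x,T^ax\in B(y,r)$, the closing lemma for expanding maps gives a fixed point of $T^a$ within $Cr$ of $y$, with $C$ independent of $a$. So the probability in (H3) vanishes when $K$ is large.

**Hypothesis (H3) in case (c).** On each branch interval $I$ of $T^a$, the derivative of $T^ax-x$ is bounded away from zero, uniformly in $a$ and $I$. Let $z_I\in\overline I$ minimise $|T^ax-x|$, with the branch extended continuously. If $0\notin B(y,r)$, $x\in I$ and $x,T^ax\in B(y,r)$, then $|y-z_I|\le Cr$. With finitely many branches, it suffices to let $Z_k$ consist of $0$ and all $z_I$ with $a\le k$.

For the Gauss map, include only those branches whose continuant $q$ is at most $16^k$. There are at most $2\cdot256^k$ of them. Given $T^ax$, each branch has conditional probability at most $Cq^{-2}$, and $q$ is at least the product of the $a$ partial quotients. For $a\le k$, the omitted branches therefore have total conditional probability at most
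$$C\sum_{I:\ q>16^k}q^{-2}\le C4^{-k}\zeta(3/2)^a\le C(3/4)^k.$$

**Case (d).** Given $\mathcal F_n$, the point $X_m$ is uniform on $q=q_n/q_m$ equally spaced points. The function $x\mapsto\mathbf 1_{D'}(x)\,\mathbb P(X_m\in D\mid X_n=x)$ has variation at most $4$. Its average over $q_N/q_n\ge2^{N-n}$ equally spaced points is within $4\cdot2^{-(N-n)}$ of its integral. This is (H2).

For (H3), let $Z_k$ be the rationals with denominator at most $2^k$. If $q\le2^k$ and $X_m,X_n\in B(y,r)$, then $\|(q-1)X_m\|<2r$, so $\operatorname{dist}(y,Z_k)\le3r$. If $q>2^k$, the conditional probability is at most $2r+2^{-k}$.

**Case (e).** By Doeblin's theorem and the boundedness of the transition density, the $g$-step densities converge to the stationary density uniformly and exponentially fast. Hence
$$\Big\|\mathcal P^g\phi-\int\phi\,d\mu\Big\|_\infty\le C\theta^g\|\phi\|_{L^1(\mu)}\qquad(g\ge1).$$
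Formula (15) holds by the Markov property. This gives (H2), and also (H3) with $Z_k=\emptyset$.

In every case these mixing estimates show that the tail $\sigma$-field is trivial. The event $A\subset\limsup_nB_n(X_n)$ is a tail event, which proves the last assertion. ∎

### Proof of Corollary 3

The first assertion follows from (i)⇔(ii) and Shepp's theorem.

When $\mu$ is Lebesgue measure, $\Gamma$ is a nonincreasing function of distance. Cauchy–Schwarz over a grid shows that every probability measure $\nu$ satisfies
$$(\nu\times\nu)\{|y-y'|<s\}\ge c\min(s,1)^d.$$
Hence $\mathcal E(\nu)\ge c\,\mathcal E(\mathrm{Leb})$. So $\mathbb T^d$ has zero capacity exactly when $\mathcal E(\mathrm{Leb})=\infty$. ∎

### Proof of Corollary 4

The lengths $\ell_n=1/n$ satisfy (S), which proves the first assertion. For Lebesgue measure and $r_n=c/n$,
$$\Gamma(y,y')=2c\log(1/|y-y'|)+O(1).$$
By Frostman's theorem, $A$ has zero capacity if $2c>\dim_HA$, and positive capacity if $2c<\dim_HA$. Applying Proposition 2 for all rational $c>0$ gives the formula.

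The Gauss density has infimum $1/(2\log2)$, approached as $y\uparrow1$. If $c\ge\log2$, then $e^{\Gamma(y,y')}\ge c'/|y-y'|$, so the circle has zero capacity. If $c<\log2$, then Lebesgue measure on a short closed interval just below $1$ has finite energy. ∎
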